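\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\W}{\mathcal W}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Convex caps of constant Gauss curvature]{At most two convex caps of given constant Gauss curvature span a convex planar boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the boundary of a smooth uniformly convex domain in a hyperplane of $\R^{n+1}$ spans at most two convex hypersurfaces of a given constant Gauss curvature on each side of the hyperplane, for every $n\geq2$. The hypersurfaces need not be graphs, and no symmetry or smallness is assumed. When two exist, they are nested, the inner one is strictly stable, and the outer one has index one. The main step is a differential inequality for Jacobi fields, obtained from the Simons identity, which shows that a branch of solutions can turn only at a maximum of the curvature. We combine it with a monotonicity formula for Minkowski combinations and a continuation argument in the enclosed volume.
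\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A round sphere of radius $R$ in a hyperplane of $\R^{n+1}$ bounds two spherical caps of any radius larger than $R$ on each side of the hyperplane. For surfaces of constant mean curvature, the persistence of the second solution under a change of the boundary is the content of Rellich's conjecture, proved by Brezis and Coron \cite{BC} and by Struwe \cite{Struwe}. An upper bound for the number of solutions is a different question, and few results of this kind are available for Plateau problems. One of them is the theorem of Meeks and White \cite{MW}, which says that two convex curves in parallel planes bound at most two minimal annuli.

This paper concerns the corresponding question for the Gauss curvature $K=\kappa_1\cdots\kappa_n$. We first recall the existence theory. A convex graph of constant Gauss curvature satisfies
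\begin{equation}\label{eq:graph}
 \det D^2u=K\bigl(1+|Du|^2\bigr)^{\frac{n+2}2}.
\end{equation}
The Dirichlet problem for \eqref{eq:graph} on convex domains was studied by Caffarelli, Nirenberg, and Spruck \cite{CNS} and by Trudinger and Urbas \cite{TU}. Hoffman, Rosenberg, and Spruck \cite{HRS} treated annular domains, Guan and Spruck \cite{GS93} radial graphs, and Guan \cite{Guan} general domains admitting a subsolution. The Plateau problem for locally convex hypersurfaces was solved by Guan and Spruck \cite{GS02} and by Trudinger and Wang \cite{TW}. Ghomi \cite{Ghomi} characterized the submanifolds which lie on closed hypersurfaces of positive curvature.

Much less is known about uniqueness. The comparison principle shows that there is at most one convex graph with given boundary values and given $K$. It gives no information once the hypersurface overhangs its boundary, as the large spherical cap does. When the boundary is a round sphere, Al\'ias, de Lira, and Malacarne \cite{ALM} proved that embedded solutions with $K>0$ are spherical caps. Their proof uses Alexandrov reflection and therefore depends on the symmetry of the boundary.

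Recently, inequalities of Brunn--Minkowski type have given uniqueness for other Monge--Amp\`ere problems without a comparison principle. Huang, Xi, and Zhao \cite{HXZ} treated the Gaussian Minkowski problem for bodies of measure at least $1/2$, and Zhou \cite{Zhou} treated the equations $\det D^2u=(-u)^p$, $p\geq n$, on convex domains. These arguments do not count the solutions of a problem in which two of them coexist.

To our knowledge, it has remained open whether the number of convex solutions with a general convex planar boundary is bounded as it is for a round one. We show that this is the case in every dimension.

\subsection{Main results}

Throughout, $n\geq2$, and $D\subset\R^n=\R^n\times\{0\}\subset\R^{n+1}$ is a bounded domain whose boundary $\Gamma$ is smooth, connected, and has positive principal curvatures. A \emph{cap} is a compact hypersurface $M$ with boundary $\Gamma$, smooth and with positive principal curvatures up to the boundary, such that $M\setminus\Gamma\subset\{x_{n+1}>0\}$ and $M\cup D$ bounds a convex body $\Omega$. It is a \emph{$K$-cap} if its Gauss curvature is the constant $K$. The volume of a cap is that of $\Omega$, and one cap \emph{lies inside} another if the same is true of their bodies.

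Let $b^{ij}$ be the inverse of the second fundamental form and let $H=\kappa_1+\cdots+\kappa_n$. The linearized curvature operator of a $K$-cap is associated with the quadratic form
\begin{equation}\label{eq:Q}
 Q(f)=\int_M\bigl(b^{ij}\nabla_if\nabla_jf-Hf^2\bigr)\,d\mu,
 \qquad f\in H^1_0(M).
\end{equation}
The \emph{index} and \emph{nondegeneracy} of a $K$-cap refer to this form. The cap is \emph{strictly stable} if $Q$ is positive definite.

\begin{theorem}\label{thm:two}
For every $K>0$ there are at most two $K$-caps. If there are two, then one lies inside the other, and they meet only along $\Gamma$, transversally. The inner cap is strictly stable, and the outer cap is nondegenerate and has index one.
\end{theorem}

The bound is attained when $D$ is a ball of radius $R$ and $K<R^{-n}$. The next result describes the range of curvatures.

\begin{theorem}\label{thm:range}
There is a number $K^*\in(0,|\Sn|/|D|]$ with the following properties.
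\begin{enumerate}
\item[(i)] For $0<K<K^*$ there is exactly one strictly stable $K$-cap. It lies inside every cap of constant curvature at least $K$.
\item[(ii)] There is no $K$-cap for $K>K^*$, and there is at most one $K^*$-cap. If a $K^*$-cap exists, then there are exactly two $K$-caps for all $K<K^*$ sufficiently close to $K^*$.
\end{enumerate}
Moreover, two caps of constant curvature which have the same volume coincide.
\end{theorem}

We do not claim that the outer cap exists for every $K<K^*$. Our estimates do not prevent it from becoming tangent to the hyperplane at a point of $\Gamma$.

Both theorems rest on a local statement, in which the boundary is arbitrary.

\begin{theorem}\label{thm:fold}
Let $X:M^n\to\R^{n+1}$ be a smooth immersion of a compact connected manifold with nonempty boundary, with unit normal $\nu$, positive principal curvatures, and constant Gauss curvature. Let $u_t$ be a smooth family of functions with $u_0=0$ and $u_t|_{\partial M}=0$, such that $X+u_t\nu$ has constant Gauss curvature $K(t)$. Suppose that $K'(0)=0$ and that $\psi=\partial_tu_t|_{t=0}$ is positive in the interior of $M$. Then $K''(0)<0$. More precisely,
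\begin{equation}\label{eq:fold}
 -\frac{K''(0)}{K(0)}\int_M\psi\,d\mu\geq
 \begin{cases}
 \displaystyle 4K(0)\int_M\psi^3\,d\mu, & n=2,\\[3mm]
 \displaystyle \frac{(n-2)^2(n+2)}{n^2}\int_M\psi|\nabla\psi|^2\,d\mu, & n\geq3.
 \end{cases}
\end{equation}
\end{theorem}

\subsection{Discussion of the proof}

We follow solutions along a curve and control the direction in which the curve can turn. This scheme is familiar from Crandall and Rabinowitz \cite{CR} and from \cite{MW}. For the semilinear equations in \cite{CR}, the direction is determined by the convexity of the nonlinearity. The main difficulty here is to find a substitute for that convexity.

Along a Jacobi field $\psi$, the trace inequality bounds the second variation of $-\log K$ from below by
\begin{equation*}
 (n-2)|\nabla\psi|^2+\frac2n\bigl(2H^2-n|A|^2\bigr)\psi^2.
\end{equation*}
For $n=2$ this equals $4K\psi^2$. For $n\geq3$ the coefficient of $\psi^2$ is negative wherever one principal curvature dominates the others, and no curvature pinching is available to exclude this. The key observation is that the Jacobi operator $L$, applied to $H\psi^2$, produces exactly the opposite curvature expression, while $\psi L(H\psi^2)$ has integral zero. The price is a quadratic form in $\nabla A$ and $\nabla\psi$. We control it by an inequality for $\nabla H$, in the spirit of the Jacobi inequalities used for Hessian estimates, see \cite{WY}. Its error term is small enough to be absorbed by $(n-2)|\nabla\psi|^2$ in every dimension.

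The global part of the proof uses convex geometry. Minkowski's inequality shows that a cap of constant curvature is determined by its volume, and the infinitesimal form of the Brunn--Minkowski inequality shows that the volume is a regular parameter. We then apply the same infinitesimal inequality to the positive and negative parts of the difference of two support functions. This gives a monotone quantity along Minkowski combinations, from which it follows that any two $K$-caps are nested.

If there were three $K$-caps, the outermost one would be a barrier for the other two. Under this barrier we obtain uniform estimates, and Theorem~\ref{thm:fold} forces the curvature to increase strictly with the volume up to the middle cap. This is impossible, since the innermost cap has the same curvature.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} contains the basic identities and the results quoted from convex geometry. In Section~\ref{sec:comparison}, we compare caps of equal volume and caps of equal curvature. Theorem~\ref{thm:fold} is proved in Section~\ref{sec:second}, and the curvature estimates in Section~\ref{sec:estimates}. In Section~\ref{sec:proof}, we carry out the continuation and prove Theorems~\ref{thm:two} and~\ref{thm:range}.

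\section{Preliminaries}\label{sec:prelim}

\subsection{Hypersurfaces of constant Gauss curvature}

Let $\nu$ be the outward unit normal, $h_{ij}=\langle\partial_i\nu,\partial_jX\rangle$ the second fundamental form, and $\W$ the Weingarten map. We write $|A|^2=\sum_i\kappa_i^2$ and $h_{ijk}=\nabla_kh_{ij}$. The latter is totally symmetric by the Codazzi equation. Set
\begin{equation*}
 \mathcal Lf=b^{ij}\nabla_i\nabla_jf,\qquad Lf=\mathcal Lf+Hf.
\end{equation*}
The tensor $Kb^{ij}$ is divergence free. Hence, when $K$ is constant, $L$ is symmetric with respect to $d\mu$ on functions vanishing on the boundary, and $Q(f)=-\int_MfLf\,d\mu$. We also write $Q(f,g)$ for the associated bilinear form.

Suppose that $K$ is constant. In an orthonormal principal frame, differentiation of $\log K$ gives
\begin{equation}\label{eq:dK}
 \sum_i\frac{h_{iik}}{\kappa_i}=0,
 \qquad
 b^{ij}\Delta h_{ij}=\mathcal C:=\sum_{i,j,k}\frac{h_{ijk}^2}{\kappa_i\kappa_j}.
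\end{equation}
Contracting the Simons identity $\Delta h_{ij}=\nabla_i\nabla_jH+H(h^2)_{ij}-|A|^2h_{ij}$ with $b^{ij}$, we obtain
\begin{equation}\label{eq:Simons}
 \mathcal LH=\mathcal C+n|A|^2-H^2\geq0.
\end{equation}

\subsection{Caps and their area measures}

Put $e=e_{n+1}$. Along $\Gamma$, the normal of a cap is
\begin{equation*}
 \nu=\sin\theta\,\nu_D+\cos\theta\,e,
\end{equation*}
where $\nu_D$ is the outward normal of $D$ in $\R^n$ and $\theta$ is the interior angle between $D$ and $M$. On $T\Gamma$, the form $h$ is $\sin\theta$ times the second fundamental form of $\Gamma$. Thus $0<\theta<\pi$.

Each tangent hyperplane of $M$ supports $\Omega$ and meets $M$ at only one point. Indeed, a second point of contact would give a segment in $\partial\Omega$. This segment would either lie in $M$, or join two points of $\Gamma$ in a supporting hyperplane of $D$ in $\R^n$. Both are excluded by the positivity of the curvatures. In particular, $\nu$ is injective.

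We use the extension theorem of Ghomi \cite{Ghomi}. It states that a smooth compact embedded submanifold, possibly with boundary, lies on a smooth closed hypersurface of positive curvature, provided that each of its points has a supporting hyperplane which meets it only at that point and has nondegenerate contact there. Consequently, every cap $M$ lies on such a closed hypersurface $\Sigma$. Since $\Sigma$ meets $\R^n$ transversally along $\Gamma$,
\begin{equation}\label{eq:ovaloid}
 M=\Sigma\cap\{x_{n+1}\geq0\}.
\end{equation}

Let $s_\Omega$ and $s_D$ be the support functions of $\Omega$ and $\overline D$ on $\Sn$, and let $\sigma$ be the standard measure on $\Sn$. Then $s_\Omega\geq s_D$, $s_\Omega(-e)=0$, and
\begin{equation}\label{eq:U}
 U:=\nu(M\setminus\Gamma)=\{s_\Omega>s_D\}.
\end{equation}
For a $K$-cap, the surface area measure of $\Omega$ is therefore
\begin{equation}\label{eq:S}
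 S_\Omega=K^{-1}\sigma|_U+|D|\,\delta_{-e}.
\end{equation}
In particular, $K|M|=\sigma(U)$. Since $|M|\geq|D|$, we have
\begin{equation}\label{eq:Kupper}
 K\leq|\Sn|/|D|.
\end{equation}

We shall use three standard facts, see Schneider \cite{Schneider}. The surface area measure is weakly continuous, and it determines a convex body up to translation. If $\Omega_0$ and $\Omega_1$ have equal volumes, Minkowski's first inequality reads
\begin{equation}\label{eq:Minkowski}
 \int_{\Sn}(s_{\Omega_1}-s_{\Omega_0})\,dS_{\Omega_0}\geq0,
\end{equation}
with equality if and only if the bodies are translates. Notice that two caps whose bodies are translates coincide, because both bodies have $\overline D$ as their face with normal $-e$.

\subsection{A Poincar\'e inequality}

The infinitesimal Brunn--Minkowski inequality goes back to Hilbert. We use the form given by Colesanti \cite{Colesanti}. If $\Sigma$ is a smooth closed hypersurface of positive curvature, $f\in C^1(\Sigma)$, and $\int_\Sigma f\,d\mu=0$, then
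\begin{equation}\label{eq:Poincare}
 Q_\Sigma(f):=\int_\Sigma\bigl(b^{ij}\nabla_if\nabla_jf-Hf^2\bigr)\,d\mu\geq0,
\end{equation}
with equality if and only if $f=\langle a,\nu\rangle$ for some $a\in\R^{n+1}$. The inequality extends to $H^1(\Sigma)$ by density. So does the equality statement, since a function attaining equality solves the elliptic equation $\nabla_i(b^{ij}\nabla_jf)+Hf=\mathrm{const}$ and is smooth.

\begin{lemma}\label{lem:spectrum}
Let $M$ be a cap. If $f\in H_0^1(M)$ is nonzero and $\int_Mf\,d\mu=0$, then $Q(f)>0$.
\end{lemma}

\begin{proof}
Extend $f$ by zero to the hypersurface $\Sigma$ in \eqref{eq:ovaloid} and apply \eqref{eq:Poincare}. In the case of equality, $f=\langle a,\nu\rangle$ vanishes on a nonempty open subset of $\Sigma$, and hence $a=0$.
\end{proof}

\subsection{The touching principle}

For two caps $M$ and $\widehat M$, we write $M\prec\widehat M$ if $M\setminus\Gamma$ lies in the interior of $\widehat\Omega$ and $\theta<\widehat\theta$ everywhere on $\Gamma$. This condition is preserved by $C^1$-small changes of the cap $M$.

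\begin{lemma}\label{lem:touch}
Let $M$ be a $K$-cap inside a $\widehat K$-cap $\widehat M$. If $K\leq\widehat K$, then $M=\widehat M$ or $M\prec\widehat M$.
\end{lemma}

\begin{proof}
Suppose that the caps are tangent at a point, either in the interior or on $\Gamma$. Near this point they are graphs of uniformly convex functions $u\geq\widehat u$ over a common domain in the tangent hyperplane. By \eqref{eq:graph} and $K\leq\widehat K$, the difference $u-\widehat u$ is a nonnegative supersolution of a linear uniformly elliptic equation. The strong maximum principle and the Hopf lemma show that it vanishes near the point. The caps then coincide by connectedness.
\end{proof}

\section{Comparison of caps}\label{sec:comparison}

In this section, we attach the index $i$ to all objects associated with a body $\Omega_i$. Thus $s_i$ is its support function and $S_i$ its surface area measure.

\subsection{Caps of equal volume}

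\begin{lemma}\label{lem:volume}
If a $K_0$-cap and a $K_1$-cap have the same volume, then they coincide.
\end{lemma}

\begin{proof}
Outside $U_0$ we have $s_1\geq s_D=s_0$. Hence \eqref{eq:S} and \eqref{eq:Minkowski} give
\begin{equation*}
 0\leq K_0\int_{\Sn}(s_1-s_0)\,dS_0
 =\int_{U_0}(s_1-s_0)\,d\sigma
 \leq\int_{\Sn}(s_1-s_0)\,d\sigma.
\end{equation*}
Interchanging the caps shows that the last integral is also nonpositive. Thus equality holds in \eqref{eq:Minkowski}, and the bodies are translates.
\end{proof}

\subsection{Caps of equal curvature}

We first prove an inequality for arbitrary convex bodies. We write $w^\pm=\max\{\pm w,0\}$.

\begin{lemma}\label{lem:monotone}
Let $\Omega_0,\Omega_1\subset\R^{n+1}$ be convex bodies, and set
\begin{equation*}
 w=s_1-s_0,\qquad
 \alpha_i=\int_{\Sn}w^+\,dS_i,\qquad
 \beta_i=\int_{\Sn}w^-\,dS_i.
\end{equation*}
If these four integrals are positive, then
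\begin{equation}\label{eq:monotone}
 \frac1{\alpha_0}-\frac1{\beta_0}\leq\frac1{\alpha_1}-\frac1{\beta_1}.
\end{equation}
\end{lemma}

\begin{proof}
The four integrals depend continuously on the bodies. We may therefore assume that both boundaries are smooth and have positive curvature. For $0\leq t\leq1$, let $\Omega_t=(1-t)\Omega_0+t\Omega_1$ and
\begin{equation*}
 r_t=\overline\nabla^2s_t+s_t\,\overline g,\qquad dS_t=\det r_t\,d\sigma,
\end{equation*}
where $\overline g$ and $\overline\nabla$ are the metric and the connection of $\Sn$. The cofactor tensor $c_t^{ij}$ of $r_t$ is divergence free. For every Lipschitz function $f$, it follows that
\begin{equation*}
 \frac d{dt}\int_{\Sn}f\,dS_t
 =-\int_{\Sn}c_t^{ij}\bigl(\overline\nabla_if\,\overline\nabla_jw-fw\,\overline g_{ij}\bigr)\,d\sigma
 =-Q_t(f,w).
\end{equation*}
Here $Q_t$ is the form \eqref{eq:Poincare} of $\partial\Omega_t$, transferred to $\Sn$ by the Gauss map.

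The functions $\alpha_t=\int w^+\,dS_t$ and $\beta_t=\int w^-\,dS_t$ are positive, since $w$ changes sign and $\det r_t>0$. As $Q_t(w^+,w^-)=0$, we have
\begin{equation*}
 \frac{d\alpha_t}{dt}=-Q_t(w^+),\qquad \frac{d\beta_t}{dt}=Q_t(w^-).
\end{equation*}
Consequently,
\begin{equation*}
 \frac d{dt}\left(\frac1{\alpha_t}-\frac1{\beta_t}\right)
 =\frac{Q_t(w^+)}{\alpha_t^2}+\frac{Q_t(w^-)}{\beta_t^2}
 =Q_t\left(\frac{w^+}{\alpha_t}-\frac{w^-}{\beta_t}\right).
\end{equation*}
The function in the last term has integral zero with respect to $S_t$. By \eqref{eq:Poincare} the derivative is nonnegative, which proves \eqref{eq:monotone}.
\end{proof}

\begin{proposition}\label{prop:nested}
If $M_0$ and $M_1$ are distinct $K$-caps, then $M_0\prec M_1$ or $M_1\prec M_0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:touch}, it suffices to show that one body contains the other. Suppose that this is false, and use the notation of Lemma~\ref{lem:monotone}.

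The body $\Omega_0$ is the intersection of its supporting half-spaces with normals in $U_0\cup\{-e\}$. If $\alpha_0=0$, then $s_1\leq s_0$ on this set, so that $\Omega_1\subset\Omega_0$. Therefore $\alpha_0>0$, and similarly $\beta_1>0$.

By \eqref{eq:U}, we have $\{w>0\}\subset U_1$ and $\{w<0\}\subset U_0$. Moreover, $w>0$ on $U_1\setminus U_0$, $w<0$ on $U_0\setminus U_1$, and $w(-e)=0$. Thus \eqref{eq:S} gives
\begin{equation}\label{eq:differences}
 \alpha_1-\alpha_0=\frac1K\int_{U_1\setminus U_0}|w|\,d\sigma\geq0,
 \qquad
 \beta_0-\beta_1=\frac1K\int_{U_0\setminus U_1}|w|\,d\sigma\geq0.
\end{equation}
In particular, Lemma~\ref{lem:monotone} applies, and
\begin{equation*}
 0\leq\frac1{\alpha_0}-\frac1{\alpha_1}\leq\frac1{\beta_0}-\frac1{\beta_1}\leq0.
\end{equation*}
Both integrals in \eqref{eq:differences} therefore vanish, so $U_0$ and $U_1$ agree up to a null set. By \eqref{eq:S}, $S_0=S_1$. The bodies are then translates and the caps coincide, a contradiction.
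\end{proof}

\section{The second variation of the Gauss curvature}\label{sec:second}

In this section, $X:M\to\R^{n+1}$ is any immersion with positive principal curvatures and constant Gauss curvature $K$. For a small function $u$, we denote the Gauss curvature of $X+u\nu$ by $K[u]$.

\subsection{Expansion of the curvature}

\begin{lemma}\label{lem:expansion}
For every smooth function $\psi$,
\begin{equation}\label{eq:expansion}
 \log K[t\psi]=\log K-tL\psi-\frac{t^2}2R(\psi)+O(t^3),
\end{equation}
where
\begin{equation}\label{eq:R}
 R(\psi)=(n-2)|\nabla\psi|^2-2|A|^2\psi^2+\tr N^2,
 \qquad N=\psi\W-\W^{-1}\nabla^2\psi.
\end{equation}
\end{lemma}

\begin{proof}
Put
\begin{equation*}
 P=\operatorname{Id}+u\W,\qquad Y=P^{-1}\nabla u,\qquad v=\sqrt{1+|Y|^2}.
\end{equation*}
The immersion $X+u\nu$ has tangent vectors $P\partial_i+u_i\nu$ and unit normal $(\nu-Y)/v$. Its fundamental forms satisfy $\det\widetilde g=v^2(\det P)^2\det g$ and
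\begin{equation*}
 v\widetilde h_{ij}=h_{ij}+u(h^2)_{ij}-\nabla_i\nabla_ju
 +u_ih_{jk}Y^k+u_jh_{ik}Y^k+u\,h_{ijk}Y^k.
\end{equation*}
Hence, in an orthonormal frame for $g$,
\begin{equation*}
 \log K[u]=\log\det(v\widetilde h)-(n+2)\log v-2\log\det P.
\end{equation*}
Now take $u=t\psi$. Since $b^{ij}h_{ijk}=0$ by \eqref{eq:dK}, we have, up to terms of order $t^3$,
\begin{align*}
 \log\det(v\widetilde h)&=\log K+t\tr N+t^2\Bigl(2|\nabla\psi|^2-\frac12\tr N^2\Bigr),\\
 \log v&=\frac{t^2}2|\nabla\psi|^2,\qquad
 \log\det P=tH\psi-\frac{t^2}2|A|^2\psi^2.
\end{align*}
Together with $\tr N=2H\psi-L\psi$, these formulas give \eqref{eq:expansion}.
\end{proof}

Suppose that $L\psi=0$. Then $\tr N=2H\psi$. Since $N$ is conjugate to a symmetric endomorphism, $\tr N^2\geq4H^2\psi^2/n$, and hence
\begin{equation}\label{eq:Rlower}
 R(\psi)\geq(n-2)|\nabla\psi|^2+\frac2n\bigl(2H^2-n|A|^2\bigr)\psi^2.
\end{equation}

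\subsection{A gradient inequality for the mean curvature}

\begin{lemma}\label{lem:gradient}
In an orthonormal principal frame,
\begin{equation}\label{eq:gradient}
 \mathcal C\geq\sum_k\frac{2(\nabla_kH)^2}{\kappa_kE_k},
 \qquad
 E_k=H+\frac{n-2}n\kappa_k.
\end{equation}
\end{lemma}

\begin{proof}
Discard the terms of $\mathcal C$ with three distinct indices. By the symmetry of $h_{ijk}$, we obtain $\mathcal C\geq\sum_k\mathcal C_k$, where
\begin{equation*}
 \mathcal C_k=\sum_i\frac{h_{iik}^2}{\kappa_i^2}+2\sum_{i\neq k}\frac{h_{iik}^2}{\kappa_i\kappa_k}.
\end{equation*}
Fix $k$ and set $c_i=h_{iik}/\kappa_i$. Then
\begin{equation*}
 \kappa_k\mathcal C_k=\kappa_kc_k^2+\sum_{i\neq k}(\kappa_k+2\kappa_i)c_i^2.
\end{equation*}
By \eqref{eq:dK}, $\sum_ic_i=0$, so that $\nabla_kH=\sum_i(\kappa_i-\kappa_k/n)c_i$. The Cauchy--Schwarz inequality yields
\begin{equation*}
 (\nabla_kH)^2\leq\kappa_k\mathcal C_k
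 \left[\frac{(n-1)^2}{n^2}\kappa_k+\sum_{i\neq k}\frac{(\kappa_i-\kappa_k/n)^2}{\kappa_k+2\kappa_i}\right].
\end{equation*}
For $i\neq k$,
\begin{equation*}
 \frac{(\kappa_i-\kappa_k/n)^2}{\kappa_k+2\kappa_i}
 \leq\frac{\kappa_i^2+\kappa_k^2/n^2}{\kappa_k+2\kappa_i}
 \leq\frac{\kappa_i}2+\frac{\kappa_k}{n^2}.
\end{equation*}
The expression in square brackets is therefore at most
\begin{equation*}
 \frac{H-\kappa_k}2+\frac{n-1}n\kappa_k=\frac{E_k}2.
\end{equation*}
Summing the resulting lower bounds for $\mathcal C_k$ proves \eqref{eq:gradient}.
\end{proof}

\begin{proposition}\label{prop:key}
If $L\psi=0$, then
\begin{equation}\label{eq:key}
 R(\psi)+\frac2nL(H\psi^2)\geq\frac{(n-2)^2(n+2)}{n^2}|\nabla\psi|^2.
\end{equation}
\end{proposition}

\begin{proof}
Using $\mathcal L\psi=-H\psi$ and \eqref{eq:Simons}, we compute
\begin{equation}\label{eq:LH}
 L(H\psi^2)=\bigl(n|A|^2-2H^2\bigr)\psi^2+\mathcal C\psi^2
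 +\sum_k\frac{4\psi\,\nabla_k\psi\,\nabla_kH+2H(\nabla_k\psi)^2}{\kappa_k}.
\end{equation}
By Lemma~\ref{lem:gradient}, the sum of the last two terms is at least
\begin{align*}
 \sum_k\frac2{\kappa_k}
 \left[\frac{\bigl(\psi\nabla_kH+E_k\nabla_k\psi\bigr)^2}{E_k}-(E_k-H)(\nabla_k\psi)^2\right]
 \geq-\frac{2(n-2)}n|\nabla\psi|^2.
\end{align*}
We multiply \eqref{eq:LH} by $2/n$ and add \eqref{eq:Rlower}. The terms containing $2H^2-n|A|^2$ cancel, and we are left with
\begin{equation*}
 R(\psi)+\frac2nL(H\psi^2)\geq(n-2)\Bigl(1-\frac4{n^2}\Bigr)|\nabla\psi|^2.
\end{equation*}
This is \eqref{eq:key}.
\end{proof}

\subsection{The direction of a fold}

\begin{proof}[Proof of Theorem~\ref{thm:fold}]
Let $\chi=\partial_t^2u_t|_{t=0}$. Both $\psi$ and $\chi$ vanish on $\partial M$. Differentiating $K[u_t]=K(t)$ and using Lemma~\ref{lem:expansion} and $K'(0)=0$, we find
\begin{equation*}
 L\psi=0,\qquad \frac{K''(0)}{K(0)}=-L\chi-R(\psi).
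\end{equation*}
For every smooth $f$ vanishing on $\partial M$, the symmetry of $L$ gives $\int_M\psi Lf\,d\mu=0$. Taking $f=\chi$ and $f=H\psi^2$, we obtain
\begin{equation*}
 -\frac{K''(0)}{K(0)}\int_M\psi\,d\mu
 =\int_M\psi R(\psi)\,d\mu
 =\int_M\psi\Bigl(R(\psi)+\frac2nL(H\psi^2)\Bigr)\,d\mu.
\end{equation*}
For $n=2$, \eqref{eq:Rlower} reads $R(\psi)\geq4K\psi^2$, and we use the first equality. For $n\geq3$, we use the second equality and Proposition~\ref{prop:key}. This proves \eqref{eq:fold}. Its right-hand side is positive, since $\psi$ is positive in the interior and vanishes on the boundary.
\end{proof}

\section{Uniform curvature estimates}\label{sec:estimates}

We return to caps. The boundary barrier below is of the type used in \cite{CNS,Guan}. We include the argument because the caps are not graphs over $D$.

\begin{proposition}\label{prop:compact}
Let $\widehat M$ be a cap and let $V_0>0$. Every sequence of caps of constant curvature which lie inside $\widehat M$ and have volume at least $V_0$ has a subsequence converging smoothly, up to the boundary, to a $K$-cap with $K>0$.
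\end{proposition}

\begin{proof}
Let $M$ be such a cap, with curvature $K$. All constants below depend only on $D$, $\widehat M$, and $V_0$.

\textbf{Step 1. First-order bounds.}
Since $\Omega\subset\widehat\Omega$ has volume at least $V_0$, it contains a point $p$ of height at least $c>0$. By \eqref{eq:U}, $U$ contains a fixed neighborhood of $e$. As $|M|\leq|\partial\widehat\Omega|$, the identity $K|M|=\sigma(U)$ and \eqref{eq:Kupper} give
\begin{equation}\label{eq:Kbounds}
 C^{-1}\leq K\leq C.
\end{equation}
Moreover, $\Omega$ contains the cone over $D$ with vertex $p$, and $\widehat\theta<\pi$ on $\Gamma$. Hence, for small $t\geq0$, the section of $\Omega$ at height $t$ is within Hausdorff distance $Ct$ of $\overline D$.

Fix $y\in\Gamma$. Choose Euclidean coordinates $(\xi',\xi_n,z)$ centered at $y$, in which $\xi'\in\R^{n-1}$ is tangent to $\Gamma$, $\xi_n=x_{n+1}$, and the $z$-axis points along $-\nu_D(y)$. For some uniform $\rho,\delta>0$, $\Gamma$ is given near $y$ by $z=\varphi(\xi')$, where $\varphi(0)=0$ and $D^2\varphi\geq4\delta I$ on $\{|\xi'|\leq2\rho\}$. By the preceding paragraph, $M$ is given near $y$ by $z=u(\xi)$, where $u$ is convex on
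\begin{equation*}
 \{|\xi'|\leq2\rho,\ 0\leq\xi_n\leq2\eta\},
 \qquad |u(\xi)-\varphi(\xi')|\leq C\xi_n,
\end{equation*}
and $\eta>0$ is uniform. Convexity gives $|Du|\leq C_1$ for $|\xi'|\leq\rho$ and $0\leq\xi_n\leq\eta$.

\textbf{Step 2. Curvature at the boundary.}
Let $(u^{ij})$ be the inverse of $D^2u$, let $T=\sum_iu^{ii}$, and set
\begin{equation*}
 \mathcal P=u^{ij}\partial_i\partial_j-\frac{n+2}{1+|Du|^2}\,u_i\partial_i.
\end{equation*}
Differentiating \eqref{eq:graph} gives $\mathcal Pu_a=0$. Thus, for $a<n$,
\begin{equation}\label{eq:tangential}
 |\mathcal P(u_a-\varphi_a)|\leq C(1+T).
\end{equation}
For $\Lambda\geq\max\{\delta,\eta^{-1}\}$, consider
\begin{equation*}
 \zeta=u-\varphi+\delta|\xi'|^2+(C_1+2)\xi_n-\Lambda\xi_n^2
 \qquad\text{on } B=\{|\xi'|<\rho,\ 0<\xi_n<\Lambda^{-1}\}.
\end{equation*}
On $\overline B$ we have $\zeta\geq\delta|\xi'|^2+\xi_n$ and $|D\zeta|\leq C$, with $C$ independent of $\Lambda$. Hence
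\begin{equation*}
 \mathcal P\zeta\leq C-2\delta\sum_{a<n}u^{aa}-2\Lambda u^{nn}
 \leq C-\delta T-n\bigl(\delta^{n-1}\Lambda\det(u^{ij})\bigr)^{1/n}.
\end{equation*}
In the last step we used the arithmetic-geometric mean inequality and Hadamard's inequality. By \eqref{eq:graph} and \eqref{eq:Kbounds}, $\det(u^{ij})$ has a uniform positive lower bound. We may therefore fix $\Lambda$ so that $\mathcal P\zeta\leq-\delta(1+T)$.

The function $u_a-\varphi_a$ is bounded and vanishes on $\{\xi_n=0\}$. On the rest of $\partial B$, $\zeta$ has a uniform positive lower bound. By \eqref{eq:tangential} and the maximum principle, $|u_a-\varphi_a|\leq C\zeta$ in $B$. Since $\zeta(0)=0$, this gives $|u_{an}(0)|\leq C$. The tangential block of $D^2u(0)$ is $D^2\varphi(0)\geq4\delta I$, so \eqref{eq:graph} also bounds $u_{nn}(0)$. Thus $H\leq C$ on $\Gamma$.

\textbf{Step 3. Global and higher order bounds.}
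By \eqref{eq:Simons}, $H$ attains its maximum on $\Gamma$. Together with \eqref{eq:Kbounds}, this gives
\begin{equation*}
 C^{-1}\leq\kappa_i\leq C\qquad\text{on }M.
\end{equation*}
In local graph coordinates, the logarithm of \eqref{eq:graph} is now uniformly elliptic and concave in $D^2u$. The interior and boundary estimates of Evans and Krylov, followed by the Schauder estimates, bound all derivatives, see \cite{Krylov} and \cite[Chapter~17]{GT}. A subsequence therefore converges smoothly. The limit body contains a cone over $D$ and lies in $\widehat\Omega$, so its section by $\R^n$ is $\overline D$. Hence the limit is a cap, and its curvature is a positive constant.
\end{proof}

\section{Continuation and the proof of the main theorems}\label{sec:proof}

Let $\mathcal V\subset(0,\infty)$ be the set of volumes of caps of constant curvature. By Lemma~\ref{lem:volume}, each $V\in\mathcal V$ belongs to exactly one such cap. We denote it by $M_V$ and its curvature by $\mathcal K(V)$.

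\subsection{The volume as a parameter}

\begin{lemma}\label{lem:curve}
The set $\mathcal V$ is open, and $M_V$ and $\mathcal K(V)$ depend smoothly on $V$. For $V\in\mathcal V$, the following hold.
\begin{enumerate}
\item[(i)] The cap $M_V$ is strictly stable if and only if $\mathcal K'(V)>0$. If $\mathcal K'(V)<0$, it is nondegenerate and has index one.
\item[(ii)] If $\mathcal K'(V)=0$, then $\mathcal K''(V)<0$.
\item[(iii)] If $\mathcal K'(V)\geq0$, then $M_{V'}\prec M_V$ and $\mathcal K(V')<\mathcal K(V)$ for all $V'<V$ sufficiently close to $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $M=M_V$, and let $u\in C^{2,\alpha}(M)$ be small and vanish on $\Gamma$. Extending $u$ to the hypersurface $\Sigma$ in \eqref{eq:ovaloid}, we see that $X+u\nu$ is the upper part of a nearby closed convex hypersurface through $\Gamma$. Let $V[u]$ be the volume which it encloses together with $D$. By Lemma~\ref{lem:expansion}, the derivative of the map
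\begin{equation*}
 (u,\ell)\longmapsto\bigl(\log K[u]-\ell,\ V[u]\bigr)\in C^\alpha(M)\times\R
\end{equation*}
at $(0,\log\mathcal K(V))$ is
\begin{equation*}
 (f,c)\longmapsto\Bigl(-Lf-c,\ \int_Mf\,d\mu\Bigr).
\end{equation*}
This operator is Fredholm of index zero. If $(f,c)$ lies in its kernel, then $Q(f)=c\int_Mf\,d\mu=0$. Lemma~\ref{lem:spectrum} gives $f=0$, and hence $c=0$. The implicit function theorem and Schauder theory now yield a smooth family of caps of constant curvature, parametrized by the volume. By Lemma~\ref{lem:volume}, these are the caps $M_{V'}$ for $V'$ near $V$.

The normal velocity $\psi$ of this family at $V$ satisfies
\begin{equation}\label{eq:velocity}
 -L\psi=c:=\frac{\mathcal K'(V)}{\mathcal K(V)},
 \qquad \psi|_\Gamma=0,
 \qquad \int_M\psi\,d\mu=1.
\end{equation}
Thus $Q(\psi)=c$, and $\psi$ is $Q$-orthogonal to the hyperplane of functions with integral zero. On that hyperplane $Q$ is positive definite by Lemma~\ref{lem:spectrum}. This proves (i).

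Suppose that $c\geq0$. If $c=0$, then $Q\geq0$ and $\psi$ is a first Dirichlet eigenfunction, so it has one sign. If $c>0$, then $Q(\psi^-)=-c\int_M\psi^-\,d\mu\leq0$, so $\psi^-=0$. In both cases $\psi\geq0$ and $\mathcal L\psi\leq0$. Hence $\psi$ is positive in the interior and has positive inward conormal derivative on $\Gamma$. Theorem~\ref{thm:fold} now gives (ii). The positivity of $\psi$ gives the first assertion of (iii), and the second follows from $\mathcal K'(V)>0$ or from (ii).
\end{proof}

By (ii), $\mathcal K$ has at most one critical point on each component of $\mathcal V$. Its derivative is positive to the left of that point and negative to the right.

\subsection{Continuation under a barrier}

\begin{proposition}\label{prop:barrier}
Let $\widehat M$ be a $\widehat K$-cap. Suppose that $V_1\in\mathcal V$, $M_{V_1}\prec\widehat M$, and $\mathcal K(V_1)\leq\widehat K$. Then $(0,V_1]\subset\mathcal V$ and $\mathcal K'>0$ on $(0,V_1]$.
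\end{proposition}

\begin{proof}
Let $(V^-,V^+)$ be the component of $\mathcal V$ containing $V_1$. On any subinterval where $\mathcal K<\widehat K$, the condition $M_V\prec\widehat M$ is open, and it is closed by Lemma~\ref{lem:touch}.

Suppose that $\mathcal K'(V_1)\leq0$. Then $\mathcal K$ is strictly decreasing on $[V_1,V^+)$, so $M_V\prec\widehat M$ throughout this interval. In particular, $V^+$ is finite. Proposition~\ref{prop:compact} gives $V^+\in\mathcal V$, which is impossible because $\mathcal V$ is open.

Thus $\mathcal K'(V_1)>0$, and so $\mathcal K'>0$ on $(V^-,V_1]$. It follows in the same way that $M_V\prec\widehat M$ on this interval. If $V^->0$, Proposition~\ref{prop:compact} gives $V^-\in\mathcal V$, again a contradiction.
\end{proof}

Set
\begin{equation*}
 V^*=\sup\bigl\{V\geq0:\ (0,V]\subset\mathcal V\text{ and }\mathcal K'>0\text{ on }(0,V]\bigr\}.
\end{equation*}
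If $V\in\mathcal V$ and $\mathcal K'(V)\geq0$, then Lemma~\ref{lem:curve}(iii) allows us to apply Proposition~\ref{prop:barrier} with $\widehat M=M_V$ and with $V_1<V$ arbitrarily close to $V$. Hence
\begin{equation}\label{eq:stablebranch}
 \mathcal K'(V)\geq0\ \Longrightarrow\ V\leq V^*,
 \qquad
 \mathcal K'(V)>0\ \Longleftrightarrow\ V<V^*.
\end{equation}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Suppose that there are three distinct $K$-caps. By Proposition~\ref{prop:nested}, we may label them so that
\begin{equation*}
 M_{V_0}\prec M_{V_1}\prec M_{V_2},\qquad V_0<V_1<V_2.
\end{equation*}
Proposition~\ref{prop:barrier}, with $\widehat M=M_{V_2}$, shows that $\mathcal K$ is defined and strictly increasing on $(0,V_1]$. This contradicts $\mathcal K(V_0)=\mathcal K(V_1)$.

Now let $M_{V_1}\prec M_{V_2}$ be two $K$-caps. The same proposition gives $\mathcal K'(V_1)>0$. If $\mathcal K'(V_2)\geq0$, then \eqref{eq:stablebranch} shows that $\mathcal K$ is strictly increasing on $(0,V_2]$, contrary to $\mathcal K(V_1)=\mathcal K(V_2)$. Hence $\mathcal K'(V_2)<0$. The assertions on stability and index follow from Lemma~\ref{lem:curve}(i).
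\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
The last assertion is Lemma~\ref{lem:volume}. We prove the others in two steps.

\textbf{Step 1. The strictly stable caps.}
By \cite{CNS}, the problem $\det D^2w=1$ in $D$, $w=0$ on $\Gamma$, has a uniformly convex solution $w\in C^\infty(\overline D)$. For small $\varepsilon>0$, the implicit function theorem gives a nearby smooth solution $w_\varepsilon$ of
\begin{equation*}
 \det D^2w_\varepsilon=\bigl(1+\varepsilon^2|Dw_\varepsilon|^2\bigr)^{\frac{n+2}2}\quad\text{in }D,
 \qquad w_\varepsilon=0\quad\text{on }\Gamma.
\end{equation*}
The graph of $-\varepsilon w_\varepsilon$ is an $\varepsilon^n$-cap. It is strictly stable, because $\langle\nu,e\rangle$ solves $L\langle\nu,e\rangle=0$ and is positive up to the boundary.

By Lemma~\ref{lem:curve}(i) and \eqref{eq:stablebranch}, the strictly stable caps of constant curvature are exactly the caps $M_V$ with $V<V^*$. Hence $V^*>0$, and $\mathcal K$ is an increasing bijection from $(0,V^*)$ onto an interval $(0,K^*)$. By \eqref{eq:Kupper}, $K^*\leq|\Sn|/|D|$.

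Let $\widehat M$ be any $\widehat K$-cap. For small $\varepsilon$, the graph above lies inside $\widehat M$, since its height is at most $C\varepsilon\operatorname{dist}(\cdot,\Gamma)$ and $\widehat\Omega$ contains a cone over $D$. By Lemma~\ref{lem:touch} and continuity,
\begin{equation}\label{eq:inside}
 M_V\prec\widehat M\qquad\text{whenever }V<V^*\text{ and }\mathcal K(V)<\widehat K.
\end{equation}
Passing to the limit covers the case $\mathcal K(V)=\widehat K$ in (i). This proves (i).

\textbf{Step 2. The threshold.}
Let $\widehat M$ be a $\widehat K$-cap with $\widehat K\geq K^*$. By \eqref{eq:inside}, all caps $M_V$ with $V<V^*$ lie inside $\widehat M$. Thus $V^*$ is finite, and Proposition~\ref{prop:compact} shows that $V^*\in\mathcal V$, that $\mathcal K(V^*)=K^*$, and that $M_{V^*}$ lies inside $\widehat M$. By the definition of $V^*$, $\mathcal K'(V^*)=0$. Proposition~\ref{prop:barrier} then excludes $M_{V^*}\prec\widehat M$, and Lemma~\ref{lem:touch} gives $\widehat M=M_{V^*}$. In particular, $\widehat K=K^*$, and the cap is unique.

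If this cap exists, then $\mathcal K''(V^*)<0$ by Lemma~\ref{lem:curve}(ii). Every $K<K^*$ sufficiently close to $K^*$ is therefore attained on both sides of $V^*$. By Theorem~\ref{thm:two}, there are exactly two $K$-caps. This proves (ii).
\end{proof}

\end{document}
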